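# Every sub-parabolic growth rate occurs in the Newtonian N-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the diameter of a three-body system tends to infinity, it grows like $t$ or like $t^{2/3}$. We show that with five or more bodies, three of them of nearly equal mass, the diameter can grow like $t^\alpha$ for every $\alpha\in[0,2/3]$. More generally, we determine up to constant factors all sublinear size histories of solutions that stay away from collision. We also construct collision-free oscillatory motions for every $N\ge4$. No computer assistance is used.

## 1. Introduction

Consider masses $m_i>0$ at points $q_i\in\mathbb C$, with gravitational constant 1 and centre of mass at the origin. Let $R(t)=\max|q_i-q_j|$. Write $f\asymp g$ if $f/g$ lies between two positive constants. Call a solution *regular* if it is defined on $\mathbb R$ and its mutual distances are bounded below by a positive constant.

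### Known results

For $N=3$, Chazy [6] showed that $R\to\infty$ implies $R\asymp t$ or $R\asymp t^{2/3}$. For general $N$, Marchal and Saari [14], following Saari [19], showed that either $R/t\to\infty$, or $q_i=a_it+O(t^{2/3})$ for all $i$.

Solutions with rates $t$ and $t^{2/3}$ are constructed in great generality in [13, 18, 23], and superlinear ones in [11, 20]. The remaining case is $R=O(t^{2/3})$, to which Huang and Xue [11] reduce their conjectural classification of final motions. To my knowledge, no solution with $R\to\infty$ and $R=o(t^{2/3})$ was known, for any $N$ or any masses.

Oscillatory motions, with $\liminf R<\limsup R=\infty$, go back to Sitnikov [22] and Alekseev [1]. For three bodies in the plane they were constructed by Moeckel [15], and by Guardia, Martín, Paradela and Seara [9] whenever the masses are not all equal. For $N\ge4$, Saari–Xia [20] and Kaplan [12] obtain oscillation for certain masses by extending collinear three-body motions, which have binary collisions. Seara and Zhang [21] treat a restricted four-body problem.

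### New results

There is an absolute constant $\varepsilon_*>0$ for which Theorems 1 and 3 hold under the following hypothesis.

**(M)** $|m_i/m_j-1|<\varepsilon_*$ for $i,j\le3$. The other masses are arbitrary.

**Theorem 1.** *Let $N\ge5$ and assume (M). For every $\rho:\mathbb R\to[1,\infty)$ such that $\rho^{3/2}$ is Lipschitz, there is a regular planar solution with $R(t)\asymp\rho(t)$ on $\mathbb R$.*

The condition on $\rho$ is optimal.

**Proposition 2.** *For any masses, a solution on $\mathbb R$ with $R=o(|t|)$ satisfies $R\asymp\Phi$ for some $\Phi$ with $\Phi^{3/2}$ Lipschitz.*

Under the hypotheses of Theorem 1, and by [14], the exponents $\alpha\in[0,1]$ for which some solution has $R\asymp t^\alpha$ as $t\to+\infty$ form exactly the set
$$[0,2/3]\cup\{1\}.$$
For three bodies this set is $\{0,2/3,1\}$. Rates such as $\log\log t$ also occur, and past and future can be prescribed independently.

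**Theorem 3.** *Let $N\ge4$ and assume (M). There are $A_*,C>0$ such that, for every sequence $(A_j)_{j\in\mathbb Z}$ in $[A_*,\infty)$, there are a regular planar solution and increasing times $t_j\to\pm\infty$ with*
$$R(t_j)\le C,\qquad \Big|\max_{[t_j,t_{j+1}]}R-A_j\Big|\le C.$$
*In particular, there are regular solutions that are oscillatory in both time directions.*

I do not know whether (M) can be dropped, or whether Theorem 1 holds for $N=4$.

### Method

Our method has features in common with Pasiut's construction [17] in the restricted three-body problem. He builds covering relations along a regularized ejection–collision orbit, closes them up by reversibility, and attaches a chain of windows that shrink towards infinity.

We build the covering relations along *triple* ejection–collision orbits. The choice of itinerary then points the quadrupole moment of the triple. This steers a distant body through shrinking windows, and by induction gives steering clusters of any size. Finally, such a cluster juggles two further bodies so that one of them is always far away.

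The skeleton of our horseshoe is due to Moeckel [15] and Moeckel–Montgomery [16]. Their construction is topological, so we prove the hyperbolicity that we need. Steering slow variables by a horseshoe appears in [5]. Choosing symbols adaptively on unstable discs is the blender idea [4], used for three bodies in [10]. The feedback rule in Lemma 8 is Blackwell's [3].

### Notation

Put $\langle a,b\rangle=\operatorname{Re}(\bar ab)$. *Cluster $k$* consists of bodies $1,\dots,k$. It has mass $M_k$, centre of mass $g_k$, internal energy $H_k$ and internal angular momentum $J_k$. For $\omega\in\mathbb C$ with $|\omega|=1$, put
$$I_k=\sum_{i\le k}m_i|q_i-g_k|^2,\qquad Q_k=\sum_{i\le k}m_i(q_i-g_k)^2,\qquad \Theta_k^\omega=\langle\omega,Q_k\rangle-\tfrac13I_k.$$

## 2. A horseshoe that can be pointed

In this section there are three unit masses, with energy $-1$ and angular momentum $c\ge0$. Put
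$$z_1=(q_2-q_1)/\sqrt2,\qquad z_2=\sqrt{2/3}\,\big(q_3-\tfrac12(q_1+q_2)\big).$$
Then $I_3=|z_1|^2+|z_2|^2=:r^2$ and $Q_3=z_1^2+z_2^2$.

The shape $n=[z_1:z_2]$ is a point of the unit sphere, which carries the metric $\frac14|dn|^2$ of curvature 4. The force function is $U(n)/r$, with
$$U(n)=\sum_{l=1}^3(1+n\cdot n_l)^{-1/2},$$
where the $n_l$ are equatorial unit vectors $120^\circ$ apart. The poles are the equilateral shapes. There $U=3$ and its Hessian is $\frac92\mathrm{Id}$.

Let a prime denote $r^{3/2}\,d/dt$, and put $v=r^{1/2}\dot r$, $w=n'$, $\kappa=cr^{-1/2}$. The reduced equations in McGehee's form are
$$r'=rv,\qquad v'=\tfrac12v^2+\kappa^2+|w|^2-U,\qquad \nabla_ww=\nabla U-\tfrac12vw+2\kappa w^\perp,\tag{1}$$
with $v^2+\kappa^2+|w|^2=2U-2r$.

For $c=0$, each pole gives an ejection equilibrium ($r=0$, $w=0$, $v=\sqrt6$) and a collision equilibrium ($v=-\sqrt6$). The unstable manifold $W^u$ of the first and the stable manifold $W^s$ of the second have dimension 3 in the 5-dimensional energy level. The isosceles motions
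$$(z_1,z_2)=re^{i\phi}(\cos\psi,\,i\sin\psi),\qquad\phi\text{ constant},$$
form an invariant subsystem. On it $Q_3=r^2e^{2i\phi}\cos2\psi$, and $\phi$ is the direction of the base.

**Lemma 4.** *For $c=0$ there is an isosceles orbit without binary collisions, from an equilateral ejection to an equilateral collision, along which $W^u$ and $W^s$ are transverse and*
$$\int r^2\cos2\psi\,dt\ge0.9\int r^2\,dt.$$

*Proof.* With $\chi=\cos2\psi$ we have $U=(1+\chi)^{-1/2}+2(1-\chi/2)^{-1/2}$. This increases from $3$ to $5/\sqrt2$ on $0\le\chi\le1$.

*A connection.* On $r=0$ we have $v'=w^2/2$. Follow the unstable branch of the ejection equilibrium at $\psi=\pi/4$ that enters $|\psi|<\pi/4$. On it $2U\ge v^2>6$, so it stays in this strip. It therefore converges to the Euler equilibrium $\psi=w=0$, $v=v_E$, where $v_E^2=5\sqrt2$.

*A spiral.* In the isosceles energy level, the Euler equilibrium has the eigenvalue $v_E$ and the two non-real roots of $\lambda^2+\frac12v_E\lambda+7/\sqrt2=0$. Belitskii's theorem [2] gives a $C^1$ linearization of a hyperbolic equilibrium if there is no relation $\operatorname{Re}\lambda_i=\operatorname{Re}\lambda_j+\operatorname{Re}\lambda_l$ with $\operatorname{Re}\lambda_j<0<\operatorname{Re}\lambda_l$. It applies here.

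In linearizing coordinates, $a'=v_Ea$ and $y'=\mathsf Ay$ with $y\in\mathbb R^2$. The isosceles part of $W^u$ is transverse to $r=0$, so it contains a $C^1$ curve $y=y_0(a)$ with $y_0(0)\ne0$. Its trace on $a=1$ is $\tau\mapsto e^{\mathsf A\tau}y_0(e^{-v_E\tau})$.

Transport this trace along the homothetic orbit $\psi\equiv0$ to the section $v=0$, with coordinates $(\psi,w)$. We obtain a curve $\Gamma(\tau)\to0$ with
$$d\Gamma/d\tau=\mathsf B\Gamma+o(|\Gamma|),$$
where $\mathsf B$ is conjugate to $\mathsf A$. It crosses both axes infinitely often.

By reversibility, the reflection of $\Gamma$ in either axis lies in the stable manifold of an equilateral collision. At the crossings with the two axes, the tangent directions of $\Gamma$ tend to the two columns of $\mathsf B$. The off-diagonal entries of $\mathsf B$ are nonzero because its eigenvalues are not real. Some diagonal entry is nonzero because its trace is. Hence, on at least one axis, all late crossings are transverse intersections of $\Gamma$ with its reflection.

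The corresponding orbits converge to the chain formed by the connection, the Euler homothetic orbit and a reversed connection. So they avoid binary collisions. For small $r_1$ we have $|v|\ge1$ on $r\le r_1$, so this region contributes $O(r_1^{7/2})$ to the two integrals. Elsewhere $\psi\to0$. This gives the integral inequality for late crossings.

*The normal direction.* By reflection symmetry, the shape variation $y$ normal to the isosceles meridian decouples. It satisfies
$$y''+\tfrac12vy'=(U_{yy}-4w^2)\,y.$$
For $0\le\chi\le1$,
$$U_{yy}=\frac{2\chi}{(1+\chi)^{3/2}}-\frac{2\chi}{(1-\chi/2)^{3/2}}+\frac{9/2}{(1-\chi/2)^{5/2}}\ge\big(\tfrac92-2\chi\big)\big(1+\tfrac54\chi\big)\ge\tfrac92.$$
On the limiting chain $4w^2\le4(5\sqrt2-6)<4.3$. So $U_{yy}-4w^2>0$ along nearby orbits. By the maximum principle, no nonzero $y$ decays at both ends. This proves transversality in the full energy level. ∎

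By symmetry, three such orbits leave each pole, one for each choice of base. Let $\mathbb D$ be the closed unit disc in $\mathbb R^2$.

**Proposition 5.** *There are $c,b_0>0$ and two local sections in $\{H_3=-1,J_3=c\}$ with coordinates $(u,s,\phi)\in\mathbb D^2\times S^1$, on which rotations act by translating $\phi$. From each section there are three collision-free transitions $(u,s,\phi)\mapsto(u^+,s^+,\phi+\Delta\phi)$ to one of the sections, of duration $\Delta t$, with these properties.*

*(a) The quantities $u,s^+,\Delta\phi,\Delta t$ are smooth functions of $(u^+,s)$ near $\mathbb D^2$, with Lipschitz constants at most $10^{-4}$. Also $|u|,|s^+|\le\frac12$.*

*(b) For every unit $\omega$ and every $\phi_0$, one of the three transitions satisfies $\int\Theta_3^\omega\,dt\ge b_0$ on all its orbits with $|\phi-\phi_0|\le10^{-2}$.*

Products carry the maximum norm. Part (a) is a covering relation with a cone condition.

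*Proof.* **Passage near triple collision.** Near a pole use coordinates $\xi=(n,w)\in\mathbb R^4$, centred at the pole. Put $\phi=\arg z_1$ and
$$\sinh\sigma=v/\kappa,\qquad\varrho^2=v^2+\kappa^2,\qquad\beta=r\varrho^2=c^2\cosh^2\sigma.$$
By (1), $\varrho^2=2U-|w|^2-2\beta/\varrho^2$ and $\sigma'=(U-2r)/\varrho$. For small $(\xi,\beta)$, the root $\varrho\approx\sqrt6$ is analytic in $(\xi,\beta)$. Hence
$$d\xi/d\sigma=F(\xi,\tanh\sigma,\operatorname{sech}\sigma,\beta)=\mathsf A(\sigma)\xi+\mathcal R.$$
Here $F$ is analytic, $\mathcal R=0$ at $\xi=0$, and $|\partial_\xi\mathcal R|\le C(|\xi|+\beta)$. The functions $d\phi/d\sigma$ and $dt/d\sigma$ have uniformly bounded $\xi$-derivatives.

The linear system is the shape variational equation along the parabolic Lagrange solution. We show that it has no nonzero bounded solution. Take unitary coordinates $(Z_1,Z_2)$ in which the pole is $Z_2=0$. The force function is
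$$3/|Z_1|+\tfrac34|Z_2|^2/|Z_1|^3+O(|Z_2|^3),$$
so the variational equation is $\ddot Z_2=\frac32Z_2/|Z_1|^3$. Thus $|Z_2|$ is convex on $\mathbb R$, and is constant only if it vanishes. If $Z_2/Z_1$ is bounded, then $|Z_2|=O(|t|^{2/3})$, which forces $Z_2=0$.

The limits $\mathsf A(\pm\infty)$ are hyperbolic, each with a 2-dimensional stable space. So the linear system has an exponential dichotomy on $\mathbb R$, whose projections tend to the spectral projections at $\pm\infty$ [7]. Let $\mathcal G$ be its Green function.

Fix a small $\beta_0$ and define $L$ by $c^2\cosh^2L=\beta_0$. The entry and exit sections are $\beta=\beta_0$ with $v<0$ and $v>0$ respectively. Take $a_-$ in the stable space of $\mathsf A(-\infty)$ and $a_+$ in the unstable space of $\mathsf A(+\infty)$, with $|a_\pm|\le2\varepsilon_0$. For small $\varepsilon_0,\beta_0$, the equation
$$\xi(\sigma)=\mathcal G(\sigma,-L)a_--\mathcal G(\sigma,L)a_++\int_{-L}^L\mathcal G(\sigma,\sigma_1)\mathcal R\,d\sigma_1$$
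is a contraction, uniformly in $L$. Its solution satisfies
$$|\partial_{a_\pm}\xi(\sigma)|\le Ce^{-\gamma(L\mp\sigma)},\tag{2}$$
with $C,\gamma>0$ independent of $\varepsilon_0,\beta_0,c$.

Let $c\to0$. Near $\sigma=L$ the equation converges to the Lyapunov–Perron equation for the local manifold $W^u$. Near $\sigma=-L$ it converges to that for $W^s$. So $\xi(\pm L)\to\Xi_\pm(a_\pm)$, where $\Xi_\pm$ are the graph parametrizations of these manifolds in the two sections. The contraction also works for complex $a_\pm$, so the convergence is $C^1$.

**Gluing.** On an exit section, let $u$ be the unstable component of $\xi$, and let $s$ be the stable component of $\xi-\Xi_+(u)$. Take $\beta_0$ so small that the six orbits from Lemma 4 cross the sections with $|a_\pm|<\varepsilon_0/4$. Let $\Pi_c$ be the map from exit to entry along one of them. It is smooth in $c$ up to $c=0$.

Given $(u^+,s)$, we solve
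$$\Pi_c(u,s)=\xi(-L),\qquad u^+=\text{the unstable component of }\xi(L)$$
for $(u,a_-,a_+)$. In the limit $c=0$ these equations read $\Pi_0(u,s)=\Xi_-(a_-)$ and $a_+=u^+$. They are nondegenerate at $s=0$ by transversality. So they can be solved for $|u^+|\le\varepsilon_0$, $|s|\le\varepsilon_1$ and small $c$.

As $c\to0$, we have $s^+\to0$ and $u$ tends to a function of $s$ alone, both in $C^1$. By (2), the $u^+$-derivatives of $\Delta\phi$ and $\Delta t$ are bounded independently of $\varepsilon_0,\beta_0$ once $c$ is small. All $s$-derivatives are bounded independently of $\varepsilon_1,c$. Choose $\varepsilon_0,\beta_0,\varepsilon_1,c$ small in this order, and rescale $u$ by $\varepsilon_0$ and $s$ by $\varepsilon_1$. This gives (a).

Outside the passage, a transition is close to a rotated orbit of Lemma 4, whose base is a side of the starting triangle. The passage and the discarded ends of that orbit contribute $O(\beta_0^{7/2})$ to $\int I_3\,dt$. The doubled directions of the three sides are close to $2\phi$ and $2\phi\pm2\pi/3$. One of them makes an angle with $\omega$ whose cosine exceeds $0.45$ for all $|\phi-\phi_0|\le10^{-2}$. Since $0.9\cdot0.45>1/3$, (b) follows. ∎

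## 3. Bundles of solutions

Return to $N$ bodies, scaled so that $m_1=1$. Let $D_k$ be the least distance between two bodies that are not both in cluster $k$. Put $X=(q_i-g_3)_{i>3}$ and $V=\dot X$. Extend the sections and their coordinates smoothly to nearby values of $H_3$, $J_3$ and the first three masses. The remaining variables, including time, are $\mathbf y=(\phi,t,X,H_3,J_3,V)$. We use the norm
$$\|\mathbf y\|=\max\{200|\phi|,\,200|t|,\,200|X|,\,K|H_3|,\,K|J_3|,\,K|V|\}.$$

First take $m_1=m_2=m_3$ and delete all forces involving a body $i>3$. A transition then preserves $H_3,J_3,V$ and adds $V\Delta t$ to $X$. The map
$$(u^+,s,\mathbf y)\mapsto(u,s^+,\mathbf y^+-\mathbf y)\tag{3}$$
does not depend on $\phi,t,X$. For $K$ large, $|V|\le1$ and $(H_3,J_3)$ near $(-1,c)$, its Lipschitz constant is at most $1/8$.

Changing the three masses slightly is a $C^1$-small perturbation. This fixes $\varepsilon_*$. Restoring the deleted forces is also $C^1$-small when $D_3$ is large. So there is $\delta>0$, depending on all the masses, such that in the region
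$$|H_3+1|,\ |J_3-c|,\ |V|,\ D_3^{-1}\le\delta\tag{4}$$
the derivative of (3) has norm at most $1/4$, we have $|u|,|s^+|<1$, and (b) holds with $b_0/2$.

A *disc* is the graph of a 1-Lipschitz map $u\mapsto(s,\mathbf y)$ on $\mathbb D$. On a disc, $\phi$ and $t$ vary by at most $10^{-2}$. Thus (b) applies to a whole disc at once.

The image of a disc under a transition contains a disc, provided a fixed neighbourhood of the disc in the $X$-variables lies in (4). Indeed, for each $u^+\in\mathbb D$ the equation for $u$ is a contraction. Differences between two solutions satisfy
$$|\Delta u|,\ |\Delta s^+|\le\tfrac14|\Delta u^+|,\qquad\|\Delta\mathbf y^+\|\le\tfrac12|\Delta u^+|.$$

Start from a disc $\{s=0,\ \mathbf y=\text{const}\}$ with $t=0$, $H_3=-1$, $J_3=c$. Apply finitely many transitions in this way. The solutions that end in the last disc form a nonempty compact set, which we call a *bundle*. It is a *bundle at time $t$* if their arrival times lie in $[t,t+T_*]$, where $T_*-1$ bounds the duration of a transition. A nested sequence of bundles at times tending to infinity has a common member, defined on $[0,\infty)$.

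On $[0,t]$, the members of a bundle have uniformly bounded speeds, and mutual distances uniformly bounded below. Backward contraction by $1/4$ shows that any two members satisfy
$$|q-\tilde q|+|\dot q-\dot{\tilde q}|\le Ce^{-\gamma\theta}\quad\text{at time }t-\theta,\qquad0\le\theta\le t.\tag{5}$$

**Lemma 6.** *Let $S$ be a set of bodies that contains $\{1,2,3\}$ or is disjoint from it. Suppose that at time $t$, for some member of a bundle at time $t$, its distance from the other bodies is $d$. Then the position and velocity of its centre of mass at time $t$ vary by at most $Cd^{-3}$ over the bundle.*

*Proof.* They agree for all members at time 0. At time $t-\theta$ the distance is at least $d/(C(1+\theta))$ for every member. By (5), the accelerations then differ by at most $Cd^{-3}(1+\theta)^3e^{-\gamma\theta}$. Integrate twice. ∎

We now state the property that will be proved by induction. Given constants $j_k$ and $\delta_k>0$, call a state *$k$-quiet* if
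$$D_k\ge1/\delta_k,\qquad|\dot q_i-\dot g_k|\le\delta_k\ \ (i>k),\qquad|J_k-j_k|\le\delta_k.$$

**Property $P(k)$.** There are constants $j_k,\delta_k,T_k,R_k$ and a class of bundles, called *$k$-ready*, such that:

1. Any $k$-quiet choice of the positions and velocities of the bodies $i>k$ relative to $g_k$ is realized by a $k$-ready bundle at time 0, with $J_k=j_k$.
2. Let $B$ be $k$-ready at time $t$, with all members $k$-quiet at that time, and let $|\omega|=1$. Then there is a $k$-ready $B'\subset B$ at some time $t'\in[t+1,t+T_k]$. For all its members, cluster $k$ has diameter at most $R_k$ on $[t,t']$, and $\int_t^{t'}\Theta_k^\omega\ge1$.

We call one application of item 2 a *block*.

**Lemma 7.** *$P(3)$ holds.*

*Proof.* Put $j_3=c$, and call a bundle 3-ready if its initial disc is 3-quiet. Apply the transitions given by (b) until the bundle is at time $t+T_3$. Each complete transition contributes at least $b_0/2$, and the two ends contribute at least $-C$. So a large $T_3$ gives the integral bound.

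If $\delta_3$ is then small, the conditions on $J_3,V,D_3$ in (4) persist with room to spare during this bounded time. So does the condition on $H_3$, because the conserved total energy equals $H_3+O(\delta_3)$ both initially and during the block. ∎

## 4. Steering a distant body

Assume $P(k)$. Choose a body $i>k$, called the *guest*, and put
$$x=q_i-g_k,\qquad M=M_k+m_i,\qquad\mu=m_iM_k/M.$$
For the Kepler problem $\ddot x=-Mx/|x|^3$, let $E$ be the energy, $G$ the angular momentum, $e$ the eccentricity and $\varpi$ the direction of the eccentricity vector. Put $p=(E,G,\varpi)$ and
$$|\Delta p|_\lambda=\big|(\lambda^3\Delta E,\ \lambda^{3/2}\Delta G,\ \lambda^2\Delta\varpi)\big|.$$
Balls in this norm, with $\lambda=|x|$, are our shrinking windows.

**Lemma 8.** *There are $b,\tau,C,\lambda_0>0$ with the following property. Let $p_*$ be a target value. Let $B$ be $k$-ready at time $t$, and suppose that at that time all members satisfy:*

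*(i) $|x|\ge\lambda_0$, $|x|E\le M/4$, $e\ge1/4$ and $|p-p_*|_{|x|}\le b$;*

*(ii) $|J_k-j_k|\le\delta_k/2$, and every body outside cluster $k$ other than the guest is at distance at least $|x|^{7/4}$ from all other bodies, with speed at most $\delta_k/2$ relative to $g_k$.*

*Let $\lambda=|x(t)|$ for one member. Then there is a $k$-ready $B'\subset B$ at a time $t'=t+\tau\lambda^{3/2}+O(1)$ whose members satisfy*
$$|p-p_*|_{|x|}\le b/2\quad\text{at time }t'.\tag{6}$$
*On $[t,t']$ they satisfy $\lambda/2\le|x|\le2\lambda$, $|p-p_*|_{|x|}\le C$ and $\ddot x=-Mx/|x|^3+O(|x|^{-4})$.*

We call one application a *step*. A bundle satisfying (6) is *locked* on $p_*$. Between steps the target may be moved by $b/2$ in the norm $|\cdot|_{|x|}$.

*Proof.* Scale lengths by $\lambda$ and time by $\lambda^{3/2}$, and mark scaled quantities with a hat. Then $|\Delta p|_\lambda=\lambda^2|\Delta\hat p|$. The set $\{|\hat x|=1,\ \hat E\le M/4,\ e\ge1/4\}$ is compact. Choose $\tau$ so that Kepler arcs of duration $\tau$ starting in it stay in $2/3\le|\hat x|\le3/2$. Below, $o(1)$ is uniform as $\lambda\to\infty$.

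**The equation.** Run blocks until time $t+\tau\lambda^{3/2}$ is passed. While the cluster has diameter at most $R_k$, the other bodies stay at distance at least $\lambda^{7/4}/2$. Their tidal contribution to $\ddot x$ is $O(\lambda^{-17/4})$. Outer speeds and $J_k$ change by $o(1)$. Expanding the potential of the cluster gives
$$\ddot x=-Mx/|x|^3+\lambda^{-4}(f+o(1)),$$
where, with $\nu=x/|x|$,
$$f=\frac{3M\nu}{4M_k|\hat x|^4}\Big(-I_k-3\operatorname{Re}(Q_k\bar\nu^2)+2i\operatorname{Im}(Q_k\bar\nu^2)\Big).$$
By Lemma 6, the scaled initial states of the members differ by $O(\lambda^{-5/2})$. So all members stay $O(\lambda^{-2})$-close to one scaled Kepler arc. Quietness persists, and the next block is always available.

Let $\mathsf D(\hat t)$ be the $3\times2$ matrix of derivatives of $\hat p$ with respect to velocity along this arc. Then
$$\lambda^2\Delta\hat p=\int_0^\tau\mathsf Df\,d\hat t+o(1).\tag{7}$$
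The same formula holds on subintervals, and gives the bounds on $[t,t']$.

**A force that would suffice.** The matrix $\mathsf W=\int_0^\tau\mathsf D\mathsf D^Td\hat t$ is invertible. Indeed, suppose $\ell^T\mathsf D\equiv0$. The Hamiltonian vector field of the first integral $\ell\cdot\hat p$ solves the variational equation and has zero position component. Hence it vanishes on the arc. But $dE,dG,d\varpi$ are independent, since $\{G,\varpi\}=\pm1$, both commute with $E$, and $dE\ne0$. So $\ell=0$.

By compactness, $\mathsf W^{-1}$ is uniformly bounded. Put $\pi_*=\lambda^2(\hat p_*-\hat p(t))$ for the chosen member, and $f_*=\mathsf D^T\mathsf W^{-1}\pi_*$. Then $|f_*|\le Cb$ and $\int_0^\tau\mathsf Df_*\,d\hat t=\pi_*$.

**A block can push in any direction.** Given a unit vector $d=\nu(d_1+id_2)$, put $h=-3d_1+2id_2$ and $\omega=\nu^2h/|h|$. Since $|h|\ge3|d_1|$,
$$\langle f,d\rangle=\frac{3M}{4M_k|\hat x|^4}\big(|h|\langle\omega,Q_k\rangle-d_1I_k\big)\ge\frac{3M|h|}{4M_k|\hat x|^4}\,\Theta_k^\omega.$$
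Also $|h|\ge2$, and $\hat x$ varies by $o(1)$ over a block and over the bundle. So there is $b_1>0$ such that, for every unit $d$, some block gives $\int\langle f,d\rangle\,dt\ge2b_1$ for all its members. Fix $b$ so small that $T_k|f_*|\le b_1$.

**Feedback.** Let $\mathcal E$ be the integral of $f-f_*$ in unscaled time, starting at $t$. By (5), it varies by at most $C$ over the current bundle. Its increment $\Delta\mathcal E$ in a block is bounded. In each block, choose $d$ opposite to the current $\mathcal E$ of one member. Then every surviving member satisfies
$$|\mathcal E+\Delta\mathcal E|^2\le|\mathcal E|^2-2b_1|\mathcal E|+C.$$
Hence $\mathcal E$ stays bounded independently of $\lambda$. Integration by parts gives $\int_0^\tau\mathsf D(f-f_*)\,d\hat t=O(\lambda^{-3/2})$. By (7), $|p-p_*|_\lambda=o(1)$ at time $t'$. This proves (6) for large $\lambda_0$. ∎

**Proposition 9.** *$P(k)$ holds for $3\le k<N$.*

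*Proof.* Assume $P(k)$ and take body $k+1$ as the guest. Fix a large $a$. Let $E_*,G_*$ be the energy and angular momentum of an ellipse with semimajor axis $a$ and eccentricity $1/2$. Put $j_{k+1}=j_k+\mu G_*$.

Call a bundle $(k+1)$-ready if it is $k$-ready, has $|x|\ge a/3$, and is locked on $(E_*,G_*,\varpi_*)$ for some $\varpi_*$. Item 1 follows by placing the guest on such an ellipse.

For item 2, apply Lemma 8 repeatedly. The elements stay close to those of the target, so $a/3\le|x|\le2a$ and (i) persists. In each step we may turn $\varpi_*$ by $b/(8a^2)$. After at most $n_1=n_1(a)$ steps we have $e^{2i\varpi_*}=\omega$. Keep this target for $n_2$ further steps.

On the target ellipse, the time averages of $x^2$ and $|x|^2$ are $\frac58a^2\omega$ and $\frac{11}8a^2$. Since
$$Q_{k+1}=Q_k+\mu x^2,\qquad I_{k+1}=I_k+\mu|x|^2,$$
the average of $\Theta_{k+1}^\omega$ over each Kepler period of the second stage is $\mu a^2(\frac16+o(1))$ as $a\to\infty$. So a large $n_2$ makes the total integral at least 1. This fixes $T_{k+1}$ and $R_{k+1}$.

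Finally, $\dot g_{k+1}-\dot g_k=O(a^{-1/2})$ and
$$J_k-j_k=J_{k+1}-j_{k+1}-\mu(G-G_*)=J_{k+1}-j_{k+1}+O(a^{-3/2}).$$
Choose $\delta_{k+1}$ last. If it is small enough, $(k+1)$-quietness at the start implies (ii) throughout the bounded time $T_{k+1}$. ∎

## 5. Long ellipses and the proof of Theorem 3

Fix $G_0$ large, and then $\varepsilon>0$ small. Consider targets with
$$|E_*|\le\varepsilon,\qquad|G_*-G_0|\le\varepsilon.$$
Starting from a locked bundle with $|x|\ge G_0^2/(3M)$, we may iterate Lemma 8 as long as (ii) holds and $|x|E_*\le M/8$.

To see this, note that the bounds on $p-p_*$ give $|x|E\le M/4$, and $e^2=1+2EG^2/M^2\ge1/4$. The inequality $G^2\le|x|^2(2E+2M/|x|)$ then restores $|x|\ge G_0^2/(3M)$. So (i) persists. Throughout,
$$|\dot x|\le C/G_0,\qquad|G-G_*|\le CG_0^{-3}.\tag{8}$$

Writing now $r=|x|$, we have
$$r^2\dot r^2=2E_*r^2+2Mr-G_*^2+O(G_0^{-2}),\qquad\ddot r=G^2/r^3-M/r^2+O(r^{-4}).$$
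So $r$ is monotone except near the apsides of the target conic, where it turns around. Each pericentre passage contains the start of a step with $r\le2G_0^2/M$. For small $\varepsilon$ this gives the following rule.

**Switching rule.** At each pericentre passage, the target may be replaced by any other such target within Euclidean distance $\varepsilon$.

*Proof of Theorem 3.* Take $k=N-1$ and $A_*\ge M/\varepsilon$. Start at pericentre, and use the target $(-M/A_j,G_0,0)$ on the $j$-th revolution. Conservation of angular momentum gives $J_k-j_k=-\mu(G-G_0)$, so (ii) holds forever by (8).

At the $j$-th apocentre, $1/r=1/A_j+O(r^{-2})$, so $r=A_j+O(1)$. A common member of the nested bundles realizes the sequence for $j\ge-n$.

Translate time so that $t_0=0$, and let $n\to\infty$. Speeds are uniformly bounded, and mutual distances are uniformly bounded below. Each $t_{j+1}-t_j$ is bounded above in terms of $A_j$, and uniformly below. So a subsequence converges to the required solution. ∎

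## 6. Exchange orbits

For Theorem 1 we take $k=N-2$, so there are two guests. In this section we replace the cluster by a point of mass $m_0=M_k$. We call the resulting three-body problem the *model*.

When one guest is near the cluster, describe it by $x$ and $p$. Describe the far guest by $Y=(y,\dot y)$, relative to the centre of mass of the other two points. Write $\ddot x=-Mx/|x|^3+f$. Levi-Civita's variables $x=\zeta^2$, $dt=|x|\,ds$ give
$$\zeta_{ss}=\tfrac12E\zeta+\tfrac12|\zeta|^2\bar\zeta f,\qquad E_s=\langle2\zeta\zeta_s,f\rangle,\qquad Y_s=|\zeta|^2\dot Y,\tag{9}$$
with $2|\zeta_s|^2=M+E|\zeta|^2$.

In the model these equations are analytic at $\zeta=0$, and $f=O(|\zeta|^2)$. We have $G=2\operatorname{Im}(\bar\zeta\zeta_s)$, and the eccentricity vector is $(E\zeta^2-2\zeta_s^2)/M$. So $(Y,p)$ are analytic local coordinates on the pericentre section $\langle\zeta,\zeta_s\rangle=0$, in which collision is $G=0$. Moreover,
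$$(Y,p)\text{ changes by }O(|x|^{3/2})\text{ between pericentre and a nearby point }x.\tag{10}$$

An *exchange orbit* is a collinear model solution, with the cluster in the middle, that has the following properties.

- It starts at a binary collision of the cluster with one guest. The other guest is then moving inward with negative Kepler energy.
- Its next collision is a binary collision of the cluster with the other guest. The first guest is then moving outward with negative Kepler energy.

Its *ratio* is the Kepler apocentre distance of the final far guest divided by that of the initial far guest.

Near such an orbit, the flow defines an analytic map $\Psi:(Y,p)\mapsto(Y^+,p^+)$ between the two pericentre sections. Call the orbit *nondegenerate* if $\partial G^+/\partial\varpi\ne0$.

**Lemma 10.** *For either choice of the initial near guest, there are nondegenerate exchange orbits with ratio greater than $3$, and with ratio less than $1/3$.*

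*Proof.* **Large ratios.** Order the points as $q_-\le q_0\le q_+$. Start $q_+$ at $y=1/2$, moving inward with Kepler apocentre 1. Eject $q_-$ from $q_0$ with energy $E$. Until the next collision, $q_+$ is positive, concave and decreasing. So a collision occurs within a bounded time.

For very negative $E$, the point $q_-$ falls back first. For large $E$, rescale time by $\sqrt E$, so that the gravitational constant becomes $\epsilon=1/E$. Put $X=q_+-q_0$ and $Z=q_0-q_-$. As $\epsilon\to0$, the motion tends to the free motion
$$Z=\sqrt2\,t,\qquad X=\tfrac12-\vartheta Z,\qquad\vartheta=m_-/(m_0+m_-).$$
This holds up to the collisions, since the Kepler energy of each pair changes by $O(\epsilon)$ near its collision. Thus $q_0$ hits $q_+$, while $q_-$ is moving outward with positive Kepler energy.

Let $(E_-,\infty)$ be the maximal such interval on which the next collision is the binary collision of $q_0$ and $q_+$. Both kinds of binary collision are open conditions, so $E_-$ leads to triple collision. On that orbit $\dot q_->0$ at some earlier time. Since $q_-$ is convex, it is moving inward at the final collision for $E$ slightly above $E_-$.

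So the final value of $|y|^{1/2}\,d|y|/dt$ passes continuously from negative values to values above the escape value $\sqrt{2M_N}$. Just before it first reaches the escape value, we obtain an interval of exchange orbits with ratio greater than 3.

**Nondegeneracy.** The derivative $\partial G^+/\partial\varpi$ is analytic on $(E_-,\infty)$. It suffices to show that it is nonzero for large $E$, since its zeros are then isolated.

Varying $\varpi$ gives transverse displacements $i\eta_j$ with $\sum m_j\eta_j=0$. Put $\theta_X=(\eta_+-\eta_0)/X$ and $\theta_Z=(\eta_0-\eta_-)/Z$. In the rescaled time,
$$\frac d{dt}(Z^2\dot\theta_Z)=\epsilon m_+XZ\big(X^{-3}-(X+Z)^{-3}\big)(\theta_X-\theta_Z),$$
$$\frac d{dt}(X^2\dot\theta_X)=\epsilon m_-XZ\big(Z^{-3}-(X+Z)^{-3}\big)(\theta_Z-\theta_X).$$
Initially $\theta_Z=1$ and $Z^2\dot\theta_Z=\eta_+=\dot\eta_+=0$.

On the first half of the orbit, $X$ is bounded below and $Z$ increases. The first right-hand side is $O(\epsilon Z^2)(|\theta_Z|+|\eta_+|)$, and $\ddot\eta_+=O(\epsilon)(|\theta_Z|+|\eta_+|)$. Hence $\dot\theta_Z,\eta_+,\dot\eta_+=O(\epsilon)$. At the midpoint this gives
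$$X^2\dot\theta_X=-\vartheta/\sqrt2+o(1).$$

On the second half, $Z$ and $-\dot X$ are bounded below. Thus $|X\theta_X|\le C+C\sup|X^2\dot\theta_X|$. The second right-hand side and $\ddot\eta_-$ are both $O(\epsilon)(|X\theta_X|+|\eta_-|)$. So $X^2\dot\theta_X$ changes by $O(\epsilon)$. Its final value, which is $\partial G^+/\partial\varpi$ in these units, is therefore nonzero.

**Small ratios.** Reverse time in an orbit of ratio greater than 3, constructed with the guests interchanged. It remains to check nondegeneracy.

At either end, consider the transverse variations that preserve $G=0$ and zero total angular momentum. They form a plane, spanned by the rigid rotation and $\partial_\varpi$. The orbit is degenerate exactly when $d\Psi$ maps the initial plane onto the final one. This condition is invariant under time reversal. ∎

## 7. Proof of Theorem 1

Fix the four exchange orbits of Lemma 10. Fix $G_0$ and $\varepsilon$ as in Section 5, for both guests. Then fix $\varepsilon'\ll\varepsilon$ and a large constant $C_0$ depending on the exchange orbits.

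A *catch at scale $A$* is a $k$-ready bundle with the following properties. For one member, the Kepler energy of the far guest is $-M_N/A$. For all members:

- the far guest moves outward, with $|y|\ge A/C_0$;
- the near guest moves inward, with $C_0^{-1}\le|x|/A^{5/9}\le C_0$ and $|E|\le C_0/A$;
- $|G-G_0|$, $|J_k-j_k|$ and $|\varpi-\arg y|$ are at most $\varepsilon'$.

For every large $A$, item 1 of $P(k)$ gives a catch at time 0 with $G=G_0$ and $y$ moving radially. Its total angular momentum $j_k+\mu G_0$ is independent of $A$, and is the same for all members. We consider only bundles descending from these catches.

**Lemma 11.** *There is $C_1$ such that, for all large $A$, a catch at scale $A$ contains a later catch at scale $A^+$. We may choose whether $2A\le A^+\le C_1A$ or $A/C_1\le A^+\le A/2$. The elapsed time lies in $[1,C_1A^{3/2}]$, and meanwhile $A/C_1\le R\le C_1A$.*

*Proof.* Here $o(1)$ refers to $A\to\infty$. *Scaled* means that lengths are divided by $A$ and time by $A^{3/2}$. Rotate so that $\arg y=0$ for one member at the catch. Let $(Y_0,E_0,0,0)$ be the initial data of the chosen exchange orbit, normalized to apocentre 1.

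**Parking.** Define $G_*$ by $j_k+\mu G_*=J_k+\mu G$, evaluated for one member at the catch. Then $G_*=G_0+O(\varepsilon')$. By Lemma 6 and the common total angular momentum, the same identity holds up to $o(1)$ for all members.

Lock on the current elements of one member, as Lemma 6 allows. The near guest reaches pericentre in time $O(A^{5/6})$. There, switch to the target with energy $-\varepsilon/2$, angular momentum $G_*$ and the same $\varpi$. The guest now circles the cluster with bounded period.

During parking and the throw described below, $|y|\asymp A$ and $|x|^{7/4}=O(A^{35/36})$. The torque of the far guest on the other $N-1$ bodies is $O(|x|^2A^{-3})$. Its integral over both stages is $O(A^{10/9+5/6-3}+A^{-3/2})$. Therefore
$$J_k-j_k=-\mu(G-G_*)+o(1).\tag{11}$$
Together with (8), these facts verify hypothesis (ii) of Lemma 8 throughout.

The scaled $Y$ follows Kepler's equation up to $o(1)$. Its scaled angular momentum is $O(A^{-1/2})$, by conservation of the total. So it passes apocentre and comes within $o(1)$ of $Y_0$, at a time of order $A^{3/2}$ after the catch.

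**Throwing.** At the next pericentre passage of the near guest, let $Y_1=Y_0+o(1)$ be the scaled far state of one member. By nondegeneracy and the implicit function theorem, there is $\varpi_1=o(1)$ such that
$$\Psi(Y_1,E_0,A^{-1/2}G_*,\varpi_1)\quad\text{has}\quad G^+=A^{-1/2}G_0.\tag{12}$$
Switch to the target $(E_0/A,G_*,\varpi_1)$, which the switching rule allows. Keep it until the first step that ends with $|x|\ge A^{5/9}$ for some member.

This takes scaled time $O(A^{-2/3})$, so the scaled far state is now $Y_1+O(A^{-2/3})$. By (6), the scaled errors in $E,G,\varpi$ are $O(A^{-2/3})$, $O(A^{-4/3})$ and $O(A^{-10/9})$. By (11), $J_k=j_k+o(1)$.

For each member, take the model solution with the same scaled state. The scaled value of $|x|$ is of order $A^{-4/9}$. By (10), the data of this model solution at its preceding pericentre differ by $O(A^{-2/3})$ from the argument of $\Psi$ in (12).

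**Flight.** Now run arbitrary blocks until the other guest is within $A^{5/9}$ of $g_k$ for some member. The scaled motion of $g_k$ and the two guests solves the model equations with extra accelerations $O(A^{-2}|x|^{-4})$. Here $|x|$ is the smaller scaled distance from a guest to $g_k$.

Near either end of the flight, this perturbs (9) by $O(A^{-2}|\zeta|^{-7})$. There $|\zeta|\ge\frac12A^{-2/9}$, and $\zeta_s$ is close to a nonzero constant. So the integral of the perturbation is
$$O\big(A^{-2}(A^{-2/9})^{-6}\big)=O(A^{-2/3}).$$
In the middle of the flight the perturbation is $O(A^{-2})$. Apply Gronwall's inequality successively in the first Levi-Civita chart, in ordinary coordinates, and in the second chart. Each member stays $O(A^{-2/3})$-close to its model orbit.

The unscaled torque on the cluster from a guest at distance $r$ is $O(r^{-3})$. So $J_k$ changes by $O(A^{-5/6})$ during the flight. Outer speeds are $o(1)$ and $D_k\to\infty$. Hence quietness persists and the blocks remain available. The model orbit reaches $|\zeta|=O(A^{-1/2})$, so the stopping distance is indeed reached.

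By (10) and (12), at the end of the flight the new near guest has unscaled angular momentum
$$G=G_0+O(A^{1/2-2/3})=G_0+o(1).$$
Also $J_k=j_k+o(1)$, and the scaled $(Y,p)$ is within $o(1)$ of the final data of the exchange orbit, where $\varpi=\arg y$. These errors tend to zero with $\varepsilon'$ fixed, so they do not accumulate from one catch to the next.

We thus have a catch with the guests interchanged, and $A^+/A$ is within $o(1)$ of the ratio of the exchange orbit. An exchange orbit has no triple collision, so $R\asymp A$ throughout. ∎

*Proof of Theorem 1.* Replace $\rho$ by $\max(\kappa_0\rho,\rho_0)$, with $\kappa_0$ small and $\rho_0$ large. Since $\rho\ge1$, this changes it by a bounded factor. So we may assume that $\inf\rho$ is as large as we wish, and that the Lipschitz constant $\ell$ of $\rho^{3/2}$ satisfies $\ell C_1(2C_1)^{3/2}\le1/2$.

Start with a catch at scale $\rho(0)$. At a catch at time $t$ and scale $A$, use Lemma 11 to expand if $A\le\rho(t)$, and to contract otherwise. We claim that at every catch
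$$(2C_1)^{-1}\le A/\rho(t)\le2C_1.$$
If this holds at one catch, then $\rho^{3/2}$ changes by at most $\ell C_1A^{3/2}\le\frac12\rho(t)^{3/2}$ before the next. So $\rho$ changes by a factor between $1/2$ and 2, and our choice preserves the claim.

A common member of the nested bundles has $R\asymp\rho$ on $[0,\infty)$. Translating time gives such solutions on $[-n,\infty)$ for every $n$. They have the same comparison constants, the same bound on speeds and the same lower bound on mutual distances. A subsequence converges to a regular solution with $R\asymp\rho$ on $\mathbb R$. ∎

## 8. Proof of Proposition 2

The argument is a form of the convexity method of classical scattering theory; compare [8, 14]. For a nonempty set $S$ of bodies, put $m_S=\sum_Sm_i$ and $P_S=\sum_Sm_iq_i$. Define
$$\Phi=\max_S|P_S|/\sqrt{m_S}.$$
Then $\Phi\asymp R$. The function $\Phi(t)$ is piecewise analytic, and its derivative jumps only upward.

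Let $S$ attain the maximum, and put $d=P_S/|P_S|$. Take $i\in S$ and $j\notin S$. Comparing $S$ with $S\setminus\{i\}$ and with $S\cup\{j\}$ gives
$$\langle d,q_i\rangle\ge\frac{\Phi}{\sqrt{m_S}+\sqrt{m_S-m_i}},\qquad\langle d,q_j\rangle\le\frac{\Phi}{\sqrt{m_S}+\sqrt{m_S+m_j}}.$$
So $S$ is at distance at least $\Phi/C$ from the other bodies. Internal forces cancel in $\ddot P_S$. Hence $\ddot\Phi\ge-K\Phi^{-2}$, for a constant $K$ depending only on the masses.

While $\dot\Phi>0$, the quantity $\frac12\dot\Phi^2-K/\Phi$ is therefore nondecreasing. If it were positive at such a time, $\Phi$ would grow at least linearly afterwards, contrary to $R=o(|t|)$. The same argument applies backward in time when $\dot\Phi<0$. Thus $\Phi\dot\Phi^2\le2K$ almost everywhere, and $\Phi^{3/2}$ is Lipschitz. ∎
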